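\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{definition}{Definition}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Inn}{Inn}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\rist}{rist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\ord}{ord}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Kb}{\overline{K}}
\newcommand{\Qb}{\overline{\mathbb{Q}}_p}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\dd}{\mathrm{d}}

\begin{document}
\title[An open image theorem for postcritically finite maps]{Dynamical Galois groups, wild ramification, and an open image theorem for postcritically finite maps}
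\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K$ be a number field and let $\phi\in K(x)$ be postcritically finite, but not a power, Chebyshev or Latt\`es map. We prove an open image theorem for the Galois action on the iterated preimages of an arbitrary non-postcritical basepoint $\alpha$. If $\phi$ has no periodic critical point, then the image has finite index in the arithmetic iterated monodromy group if and only if $(\alpha,\alpha)$ lies on no periodic curve other than the diagonal. In general, the same holds up to a virtually nilpotent quotient, which cannot be avoided. Moreover, the image is open at all but finitely many points of any non-periodic backward orbit. The results are unconditional. In place of primitive prime divisors and the Kodaira--Spencer map, we use a derivation constructed from the wild ramification at a single prime.
\end{abstract}
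\maketitle

\section{Introduction}
Let $\phi\in K(x)$ be a rational map of degree $d\geq2$ over a number field $K$, and let $\alpha\in\PP^1(\Kb)$. We study the Galois group $\Gamma_\alpha$ over $K(\alpha)$ of the field generated by all iterated preimages of $\alpha$. By analogy with Serre's open image theorem \cite{Serre}, one expects $\Gamma_\alpha$ to be as large as the geometry of $\phi$ allows.

For $x^d+f$ over $\FF_p(t)$, Hindes \cite{Hindes} proved a theorem of this kind. There, a non-zero Kodaira--Spencer map gives height bounds, the height bounds give primitive prime divisors in the critical orbit, and these primes give new ramification at every level. However, the closest relatives of Serre's representations come from \emph{postcritically finite} (PCF) maps, those for which the set $P$ of critical values of all iterates is finite. For such maps only finitely many primes ramify in the entire tower \cite{Finram}, so there are no primitive primes to use.

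To state the problem precisely, let $t$ be an indeterminate, and let $\GG$ and $G$ be the Galois groups of the iterated preimages of $t$ over $K(t)$ and over $\Kb(t)$. These are the arithmetic and geometric iterated monodromy groups of $\phi$. If $\alpha\notin P$, then specialization embeds $\Gamma_\alpha$ in $\GG$, and it is a standard question whether $[\GG:\Gamma_\alpha]$ is finite whenever $\alpha$ has no dynamical symmetry; see \cite[Question 1.1]{BDGHT} and \cite[Question 1.1]{BGJT}.

For PCF maps, a positive answer is known for suitably generic basepoints in certain families. These include $x^2-1$ \cite{Basilica}, some Belyi maps \cite{BFHJY,BEK}, and maps whose monodromy group has prime power order, for which Benedetto, Ghioca, Juul and Tucker \cite{BGJT} show that $\Gamma_\alpha=\GG$ outside of a thin set. Here we treat all degrees and all basepoints.

\begin{definition}
We call $\phi$ \emph{special} if it is a Latt\`es map or is conjugate to $x^{\pm d}$ or $\pm T_d$. Following Pakovich \cite{Pak}, we call $\phi$ a \emph{generalized Latt\`es map} if there is a non-trivial orbifold $(\PP^1,\nu)$ such that $\nu(\phi(z))=\nu(z)\gcd(\deg_z\phi,\nu(\phi(z)))$ for all $z$. Special maps are examples. A \emph{periodic curve} is an irreducible curve in $\PP^1\times\PP^1$ over $\Kb$ that is mapped onto itself by an iterate of $(\phi,\phi)$.
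\end{definition}

\begin{thm}\label{thm:open}
Let $\phi$ be PCF and not special, and let $\alpha\in\PP^1(K)\smallsetminus P$. Then the following are equivalent:
\begin{enumerate}
\item the diagonal is the only periodic curve through $(\alpha,\alpha)$;
\item $\Gamma_\alpha$ contains a closed normal subgroup $R$ of $G$ such that $G/R$ is virtually nilpotent.
\end{enumerate}
If $\phi$ has no periodic critical point, then these conditions hold if and only if $[\GG:\Gamma_\alpha]$ is finite.
\end{thm}

Condition (1) forces $\alpha$ to be non-periodic. It says nothing more when $\phi$ is not a generalized Latt\`es map and the iterates of $\phi$ commute only with one another \cite{Pak}. When $\phi$ has a periodic critical point, Kummer theory can make the index infinite, but the loss is negligible: on the $n$-th level the index is at most $C^n$, in a group of order at least $\exp(d^n/C)$; see Remark \ref{rem:Kummer}. The main step towards Theorem \ref{thm:open} is the following result, which has no exceptions of either kind.

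\begin{thm}\label{thm:full}
Let $\phi$ be PCF and not special, and let $\alpha\in\PP^1(K)$ be non-periodic. Then $\Gamma_\xi$ is open in $\GG$ for all but finitely many $\xi\in\bigcup_n\phi^{-n}(\alpha)$. If $\phi$ is not a generalized Latt\`es map, then $\Gamma_\xi\supseteq G$ for all but finitely many such $\xi$.
\end{thm}

In particular, the number of irreducible factors of $\phi^n(x)-\alpha$ is bounded, as conjectured by Jones and Levy \cite{JL}. One may view Theorem \ref{thm:full} as a Hilbert irreducibility theorem for an infinite cover at points of unbounded degree; compare Zannier's results for algebraic groups \cite{Zan}.

The proofs rest on a substitute for the Kodaira--Spencer map. A PCF map has negative Lyapunov exponent at some prime $p$, and we show that the K\"ahler differentials $\dd\xi$ of deep preimages have large order at $p$. This lets us differentiate with respect to $\xi$ inside $K(\xi)$. Equidistribution transfers the resulting derivation to any cover of $\PP^1$ to which the points $\xi$ lift, and this severely restricts such covers. Finally, a group-theoretic criterion passes from finite levels to the whole tree. The idea of playing ramification against small height goes back to Amoroso and Dvornicich \cite{AD}, and our local arguments adapt ideas of Tate \cite{Tate}, Fontaine \cite{Fon} and Faltings \cite{Fal}.

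Until the last proof, we assume that $\phi$ is PCF and not a generalized Latt\`es map. Then no iterate of $\phi$ is one either \cite[\S2.3]{Pak}. Hence, as one sees from the ramification indices,
\begin{equation}\label{noL}
\text{no connected Galois cover of $\PP^1$ of degree $>1$ is its own pullback by an iterate of $\phi$.}
\end{equation}

\section{Sections and normal subgroups}
We use the following conventions:
\begin{itemize}
\item $T$ is the tree of words in $d$ letters, $|v|$ is the level of a vertex $v$, and $[v]\subseteq\partial T$ is the set of ends through $v$. The $n$-th vertex of an end $a$ is $a_n$.
\item All subgroups are closed. For $A\leq\Aut(T)$, we write $A'$ for the commutator subgroup, $A[n]$ for the image on level $n$, $A_v$ for the stabilizer of $v$, and $A|_v\leq\Aut(T)$ for the \emph{section}, the group that $A_v$ induces on the subtree above $v$.
\item $v*A$ is the copy of $A$ supported on $[v]$, and $A^{(n)}=\prod_{|v|=n}v*A$.
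\item $\St(n)$, $F(v)$ and $\rist(v)$ are the subgroups of $G$ acting trivially on level $n$, on $[v]$, and on $\partial T\smallsetminus[v]$, respectively.
\item $A\leq G$ is \emph{full at depth $n$} if $A|_v=G$ whenever $|v|\geq n$, and \emph{eventually full} if this holds for some $n$.
\item $\KK(x)$ is the field generated over $\Kb$ by the iterated preimages of $x$.
\end{itemize}
Choose $\Kb$-automorphisms $\iota_1,\dots,\iota_d$ of $\overline{K(t)}$ carrying $t$ to its preimages, and label the vertex $v=i_1\cdots i_n$ by $t_v=\iota_{i_1}\cdots\iota_{i_n}(t)$. Then every section of an element $g\in\GG$ lies in $gG$, and $G_v/F(v)\cong G|_v=G$. The group $G$ is transitive on $\partial T$, and its order involves only primes up to $d$. It is topologically finitely generated, since $\KK(t)$ is unramified outside of $P$.

We first collect what we need about the structure of $G$. Closely related uses of the Riemann--Hurwitz formula and of iterated commutators appear in work of Peng \cite{Peng}.

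\begin{lemma}\label{RH}
Suppose that $G_w\leq\Pi\leq G$ for some $w$ above $v$, and that $42\,\#P\,[G:\Pi]<d^{|v|}$. Then the quotient of $\Pi$ by the normal closure of $F(v)$ is virtually abelian.
\end{lemma}
\begin{proof}
By L\"uroth's theorem, the fixed fields of $\Pi$ and $\Pi_v$ have the form $\Kb(z)\subseteq\Kb(u)$. Put $m=[\Pi:\Pi_v]$ and $e=[G_v:\Pi_v]$, so that $m>42e\,\#P$. A finite quotient of the group in question defines a Galois cover of the $z$-line, with ramification indices $m_i$. Its pullback to the $u$-line lies in $\KK(t_v)$, and so has at most $e\,\#P$ branch points. Riemann--Hurwitz for $u\mapsto z$ now gives
\[\sum(1-1/m_i)\leq2+e\,\#P/m<2+1/42.\]
Hence the sum is at most $2$. Thus the cover has genus at most one, and its group has an abelian subgroup of index at most $60$. Since $\Pi$ has finitely many subgroups of index at most $60$, the claim follows.
\end{proof}

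\begin{lemma}\label{normal}
Let $R\trianglelefteq G$. If $R$ has infinite orbits on $\partial T$, or if $G/R$ is virtually abelian, then $R$ is eventually full. In particular, open subgroups are eventually full and $G$ is not virtually abelian.
\end{lemma}
\begin{proof}
The group $R|_v$ is normal in $G$ and depends only on $n=|v|$; let $Q_n$ be the quotient. If the orbits are infinite, then Lemma \ref{RH} with $\Pi=RG_v$ shows that $Q_n=\Pi/RF(v)$ is virtually abelian for large $n$. In both cases, $Q_{n+1}$ is a quotient of the open subgroup $Q_n^*\leq Q_n$ obtained by pulling back along $\phi$. The sum of the $\ell$-adic dimensions of $Q_n$ stabilizes, so $Q_n^*\to Q_{n+1}$ has finite kernel for large $n$.

Let $Z_n\leq Q_n$ be the open normal subgroup of elements with finitely many conjugates. Then $Q_{n+1}/Z_{n+1}\cong Q_n^*/(Z_n\cap Q_n^*)$ embeds in $Q_n/Z_n$, isomorphically for large $n$. The corresponding finite Galois covers are therefore successive pullbacks by $\phi$. They have a fixed degree and are unramified outside of $P$, so they repeat, and they are trivial by (\ref{noL}). Thus $Q_n=Z_n$ has open center, and hence finite commutator subgroup.

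Suppose that the $Q_n$ are infinite. Then so are their abelianizations, so the set $\Sigma_n\subseteq P$ of points with infinite inertia in $Q_n$ has at least two elements. As $\Sigma_{n+1}=\phi^{-1}(\Sigma_n)$ for large $n$, the map $\phi$ is conjugate to $x^{\pm d}$, which is excluded. So the $Q_n$ are eventually finite. Their orders stabilize, and (\ref{noL}) again makes them trivial.
\end{proof}

Let $H\leq G$ be eventually full; by Lemma \ref{normal}, so are its open subgroups. As in \cite{CRW}, call $A\leq H$ \emph{locally normal} if its normalizer in $H$ is open. Then $A|_v\trianglelefteq G$ for all deep $v$. A normal subgroup with finite orbits has trivial deep sections, because its orbit sizes on the levels stabilize. Hence $A|_v\in\{1,G\}$ for all deep $v$. The set $\supp A$ of ends with infinite $A$-orbit is therefore open and closed: on any deep level, it is the union of the $[v]$ with $A|_v=G$. It is unchanged on passing to an open subgroup of $A$. Since $G$ is non-abelian, commuting locally normal subgroups have disjoint supports. Moreover,
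\begin{equation}\label{meet}
\supp(A\cap B)=\supp A\cap\supp B,
\end{equation}
since we may assume that $A$ and $B$ normalize each other, and then $[A,B]\leq A\cap B$.

\begin{lemma}\label{support}
We have $\supp F(v)=\partial T\smallsetminus[v]$ for every vertex $v$.
\end{lemma}
\begin{proof}
We first find $j$ such that each $\St(n)$ is full at depth $n+j$. The normal subgroups $U_n=\St(n)|_v$, where $|v|=n$, satisfy $U_{n+1}\leq U_n$ and $U_{n+1}\leq U_n|_i$ for all letters $i$. Each $U_n$ acts non-trivially on level one. For otherwise $\St(n)=\St(n+1)$, and taking sections would show that all later level stabilizers agree, making $G$ finite. By compactness, $U=\bigcap U_n$ acts non-trivially on level one and satisfies $U\leq U|_i$. So $U$ has infinite orbits, and it is full at some depth $j$, as required.

Put $Z(v)=\partial T\smallsetminus\supp F(v)$, and write $a\preceq b$ if $b\in Z(a_n)$ for all $n$. By (\ref{meet}), $Z(v)=\bigcup_iZ(vi)$, so it suffices to show that $a\preceq b$ implies $a=b$. If $a\preceq b$, then $F(a_n)_{b_m}\leq F(b_m)$ for large $m$, whence $Z(b_m)\subseteq Z(a_n)$. Thus $\preceq$ is transitive, and $\Pi_0=\{g\in G:a\preceq ga\}$ is a closed subsemigroup, hence a subgroup, containing $G_a$.

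Suppose that $a\preceq b\neq a$. Then $ua\preceq ub$ for every word $u$, so that by homogeneity the orbit $\Pi_0a$ is infinite. The group $\Pi=\Pi_0\St(n)$ contains $G_{a_{n+j}}$ and has index at most $d^{n+j}/\#(\Pi_0a_n)$. Thus Lemma \ref{RH} applies to $v=a_n$ for large $n$. Since $\Pi a\subseteq Z(a_n)$, the group $F(a_n)$ has finite image in the group $\overline\Pi$ that $\Pi$ induces on $\Pi a$. This image has open normalizer, so its normal closure is finite by Dietzmann's lemma. Hence $\overline\Pi$ is virtually abelian. But $\Pi a\supseteq[a_{n+j}]$, so $G$ is a subquotient of $\overline\Pi$, a contradiction.
\end{proof}

\begin{theorem}\label{structure}
The following statements hold:
\begin{enumerate}
\item There is an eventually full subgroup $N\leq G$, normal in $\GG$, with $N^{(1)}\leq N$.
\item If $R\trianglelefteq G$ acts non-trivially on level $n$, then $R$ contains the eventually full group $(N')^{(n)}$, and $G/R$ is virtually nilpotent.
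\item If moreover $\phi$ has no periodic critical point, then $G/R$ is finite.
\item $\GG/G$ has finite rank.
\end{enumerate}
\end{theorem}
\begin{proof}
(1) By Lemma \ref{support} and (\ref{meet}), $\supp\rist(v)=[v]$. Hence $N_n=\rist(v)|_v$, where $|v|=n$, is full at some least depth $f(n)$. These groups decrease, are normal in $\GG$, and satisfy $N_{n+1}^{(1)}\leq N_n$. For $|u|=m$ and $|v|=n$, the group $\rist(uv)$ is the intersection of two normal subgroups of $G_{uv}$, namely $\rist(u)_{uv}$ and $\{g\in G_u:g|_u\in\rist(v)\}$. Wherever both have section $G$, the section of their intersection contains $G'$. So if $G'$ is full at depth $n_0$, then
\[f(m+n_0)\leq\max\{f(m)-n_0,\,f(n_0)\}+n_0.\]
Thus $f$ is bounded on the multiples of $n_0$, and by compactness $N=\bigcap N_n$ is eventually full.

(2) If $r\in R$ moves $v$, then the commutators $[[r,g],h]$ with $g,h\in v*N$ generate $v*N'$. Also $N'$ is eventually full, as its deep sections contain $G'$. Now let $R$ be full at depth $m$, so that $G_v=R_vF(v)$ for $|v|=m$. The groups $F(v)\cap\St(m)$ are normal in $\St(m)$, have trivial intersection, and have open image in $G/R$. The intersection of these images is therefore open and nilpotent.

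(3) Suppose that $G/R$ is infinite. Then for some prime $\ell$ and some open nilpotent normal subgroup $\Delta/R$, the representation $V=(\Delta/R)^{\mathrm{ab}}\otimes\mathbb{Q}_\ell$ of $G$ is non-zero. With $m$ and $v$ as above, $R$ contains $[G,N]^{(m)}$. So $V$ is a subquotient of the $\ell$-adic Lie algebra of $(G/[G,N])^{d^m}$, which is induced from $G_v$. The composition factors of the Lie algebra of $G/[G,N]$ have finite image. By Frobenius reciprocity, $V|_{G_v}$ therefore has an irreducible constituent on which $F(v)$ acts trivially. As $R_v$ acts trivially too, this constituent is trivial. Transfer now gives a non-zero homomorphism $G_v\to\mathbb{Q}_\ell$. However, the fixed field of $G_v$ is rational, so $G_v$ is generated by inertia groups, and these are finite if no critical point is periodic.

(4) Let $C\leq\GG$ consist of the elements that fix level one and centralize $G/N^{(1)}$. Then $\GG/C$ has finite rank, since $\Aut(G/N^{(1)})$ does; see \cite[Ch.~5]{DDMS}. For $\sigma\in C$, the relations $\sigma g\equiv g\sigma$ show that the first-level sections $\sigma|_i$ centralize $G/N$ and agree modulo $N$. So $\sigma\mapsto\sigma^{-1}\sigma|_i$ is a homomorphism from $C$ to the center of $G/N$, which has finite rank. If $\sigma$ is in its kernel, then $\sigma\in N\cdot(\sigma,\dots,\sigma)$. Iterating, $\sigma$ agrees with an element of $N$ on any given level, so $\sigma\in N$.
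\end{proof}

A proper subgroup of $G$ may agree with $G$ on many levels. We now show that this cannot happen at all vertices at once. When $G$ is a pro-$p$ group, this follows from the Frattini argument of \cite{BGJT}. In general, we follow the cases of the O'Nan--Scott theorem.

\begin{theorem}\label{frattini}
There is an integer $k$ with the following property: if $H\leq G$ satisfies $(H|_v)[k]=G[k]$ for all vertices $v$, then $H=G$.
\end{theorem}
\begin{proof}
Suppose that $H$ lies in a maximal open subgroup $M$. Here ``bounded'' means bounded independently of $M$ and $k$. As $G$ has finitely many subgroups of each index, we may take $k$ so large that
\begin{equation}\label{onto}
\text{for each $u$, the group $M_u$ surjects onto every quotient of $G_u/F(u)$ of bounded order.}
\end{equation}
Let bars denote images modulo the normal core of $M$, and let $j$ be maximal with $\overline{N^{(j)}}\neq1$. Each $G/N^{(s)}$ is virtually nilpotent and so has finitely many maximal subgroups. Hence we may assume that $j\geq s$, for a constant $s$ to be chosen below.

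Put $N_u=\overline{u*N}$. For $|v|=j$, the group $N_v$ is subnormal in $\overline G$, and so has trivial Frattini subgroup. It is thus a quotient of the Frattini quotient of $N/N^{(1)}$, and has bounded order. Let $L\leq\overline{N^{(j)}}$ be a minimal normal subgroup of $\overline G$, so that $\overline G=L\overline M$.

\textbf{Case 1: $L$ is abelian.} Then $L$ is its own centralizer, and $G/M$ is an affine space under $L$. Let $i\leq j$ be maximal such that $N^{(i)}$ acts non-trivially on $L$, with $i=-1$ if there is none. If $i<j$, then $L=\sum_{|v|=j}N_v$, and $N_v$ depends only on the $N^{(i+1)}$-orbit of $v$. Since $N$ has finitely many orbits on $\partial T$, the case $i=-1$ would bound $\#L=[G:M]$, contrary to (\ref{onto}). So $i\geq0$.

For $|u|=i$, put $L_u=[L,N_u]\leq N_u$. Then $F(u)$ centralizes $L_u$, and by Clifford's theorem $N_u$ has no non-zero fixed vector in $L_u$. It follows that $L=\bigoplus L_u$. Moreover, $L_u$ has bounded order. This is clear if $i=j$; otherwise, $L_u$ is generated by the projections of the boundedly many distinct $N_v$ with $v$ above $u$.

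Now $G_u$ acts transitively on the quotient of $G/M$ by $\bigoplus_{u'\neq u}L_{u'}$, and $M_u$ fixes a point of it. The group $F(u)$ acts by translations commuting with $N_u$, hence trivially. This contradicts (\ref{onto}).

\textbf{Case 2: $L$ is non-abelian.} Each simple factor of $L$ lies in a unique $N_v$ with $|v|=j$. Fix a factor $S\leq N_v$, let $u$ be the ancestor of $v$ on level $j-s$, and let $L_u$ be the product of the factors lying above $u$. By (\ref{onto}), $M_u$ and $G_u$ induce the same automorphisms of $L_u$, including all the inner ones. Hence $\overline M\cap L$ projects to a normal subgroup of $L_u$. Since $M$ permutes the simple factors transitively, either $\overline M\cap L=1$ or this projection is onto.

In the latter case, Scott's lemma expresses $\overline M\cap L$ as a product of diagonal subgroups, indexed by a $G$-invariant partition of the factors. No two factors of $L_u$ lie in the same part. As $L\not\leq\overline M$, the part of $S$ contains a factor outside of $L_u$, and so it is preserved by $u*N$. But $u*N$ moves $v$ if $s$ is large, a contradiction.

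So $\overline M\cap L=1$. Let $G_S$ be the normalizer of $S$ in $G$, and let $c:G_S\to\Aut(S)$ be conjugation. Let $\theta:G_S\to\Aut(S)$ be conjugation through the retraction $G\to\overline G/L\cong\overline M$. Then $\theta=c$ on $M\cap G_S$, the image of $\theta$ contains $\Inn(S)$, and $\theta\neq c$. Let $A=(u*N)\cap G_S$. As $A\trianglelefteq G_S$, either $\theta(A)\supseteq\Inn(S)$ or $\theta(A)=1$.

If $\theta(A)\supseteq\Inn(S)$, then $\theta$ kills $F(u)$, which commutes with $A$. The equalizer of $\theta$ and $c$ then contains both $F(u)$ and $M\cap G_S$, and has bounded index in $G_u$. By (\ref{onto}) it equals $G_S$, which is absurd.

If $\theta(A)=1$, then $\Delta=(u*N)\ker\theta$ satisfies $\Delta\cap G_S=\ker\theta$. Its index in $G_u$ is at most a constant $B$ independent of $s$, because $N$ has finitely many orbits on $\partial T$. Choose $s$ such that all subgroups of $G$ of index at most $B$ are full at depth $s$. Then by (\ref{onto}), some element of $M\cap\Delta$ induces a non-trivial inner automorphism of $S$. This contradicts $\theta=c$ on $M\cap G_S$.
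\end{proof}

\section{Wild ramification and differentials}
The weighted sum of the Lyapunov exponents of $\phi$ over all places of $K$ is the sum of the canonical heights of the critical points, and the archimedean exponents are at least $\frac12\log d$; see \cite{GOV}. Since $\phi$ is PCF, the exponent is negative at some place $\mathfrak p$ above a prime $p$. From now on:
\begin{itemize}
\item $\Kb\subset\Qb$ is an embedding above $\mathfrak p$, $\ord(p)=1$, and logarithms are to the base $p$.
\item $\mu$ is the equilibrium measure on the Berkovich line over $\mathbb{C}_p$. After enlarging $K$ and changing coordinates, $\supp\mu$ lies in the open unit disc.
\item $\xi_0\notin P$ is non-periodic, and $\phi(\xi_{n+1})=\xi_n$ for $n\geq0$. The $\xi_n$ are distinct.
\item $x_n=\sigma(\xi_n)$, where $\sigma\in\Gal(\Kb/K)$ is random for Haar measure.
\end{itemize}
We use Yuan's theorem \cite{Yuan} in the following form. Let $Y$ be an irreducible projective variety over $\Kb$ with a finite map to $(\PP^1)^r$, and take a generic sequence of points of $Y$ whose images have canonical height tending to zero. Then their Galois orbits over any number field of definition equidistribute to a probability measure $\nu_Y$ on $Y^{\mathrm{an}}$. Up to normalization, these measures are compatible with finite pullback and pushforward, and $\nu_{\PP^1}=\mu$. They give no mass to proper subvarieties \cite{CLT}.

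Let $\beta_0=-\log\phi^\#$, where $\phi^\#$ is the derivative for the chordal metric $[\cdot,\cdot]$. Thus $\int\beta_0\,d\mu>0$. If $\Phi$ is a normalized homogeneous lift of $\phi$, then
\[\beta_0(z)=\mathrm{const}-\sum_{\gamma\text{ critical}}\log[z,\gamma]+2\log\|\Phi(z)\|.\]
Define a bounded continuous function $\beta\leq\beta_0$ by replacing $[z,\gamma]$ with $\max\{[z,\gamma],\rho\}$, where $\rho>0$ is so small that $5c:=\int\beta\,d\mu>0$. Put $S_j=\sum_{i<j}\beta\circ\phi^i$.

\begin{lemma}\label{drift}
There are constants $R_0,C,\lambda>0$ such that $\mu\{S_j\leq3cj\}\leq Ce^{-\lambda j}$ and the following holds. Starting from any Berkovich point $\zeta_0$, choose successive preimages $\zeta_j$ at random, according to multiplicity. Then with probability at least $1/2$ the branch is \emph{regular}, meaning that $S_j(\zeta_j)>3cj-R_0$ for all $j$.
\end{lemma}
\begin{proof}
The Green function of $\mu$ has the form $g(z,w)=-\log[z,w]+h(z)+h(w)+\mathrm{const}$, where $h$ is continuous and $\log\|\Phi\|=d\cdot h-h\circ\phi$. Hence
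\[\beta=5c+\sum_\gamma g(\cdot,\gamma_\rho)+2h-2h\circ\phi,\]
where $\gamma_\rho$ is the point of diameter $\rho$ above $\gamma$. The mean of $g(\zeta_i,w)$ is $d^{-i}g(\zeta_0,\phi^i(w))$, and $g$ is bounded below \cite[Ch.~10]{BR}. So the mean of $S_j(\zeta_j)$ is at least $5cj-O(1)$, uniformly in $\zeta_0$. For a fixed large $j$ and a small $\lambda'>0$, the mean of $\exp(-\lambda'(S_j(\zeta_j)-4cj))$ is therefore at most one. By the Markov property, this mean is bounded for all $j$. Both claims now follow from Markov's inequality, since $\zeta_j$ has law $\mu$ if $\zeta_0$ does.
\end{proof}

By Birkhoff's theorem, the set $Z=\{\zeta\in\supp\mu:S_j(\zeta)\geq cj-R_1\text{ for all }j\}$ has positive measure for some $R_1$. It contains no classical point. Indeed, $\phi$ is $p^{-\beta}$-Lipschitz on all sufficiently small discs, so its iterates would be equicontinuous near such a point.

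We need a version of Lemma \ref{drift} for Galois orbits, which a priori may be very thin. Call an interval $I$ of positive integers \emph{bad} if $\sum_{i\in I}\beta(x_i)<c\,\#I$.

\begin{lemma}\label{bad}
The probability that $n$ lies in a bad interval of length at least $J$ tends to zero as $J\to\infty$, uniformly in $n$.
\end{lemma}
\begin{proof}
By a theorem of Baker \cite{Baker}, there is an $A>0$ such that a number field of degree $D$ contains $O(D\log2D)$ points with $\hat h_\phi\leq A/D$. Applying this to the points $\xi_m$ with $i/2\leq m\leq i$, we see that $D_i=[K(\xi_i):K]\gg i^{1/2}$.

Next we use the quantitative equidistribution theorem \cite{FRL}. It bounds the difference between the mean of $\psi(x_i)$ and $\int\psi\,d\mu$ by a constant times $(\hat h_\phi(\xi_i)+\log(2D_i)/D_i)^{1/2}$ times the sum of the Dirichlet and Lipschitz norms of $\psi$. Let $\psi$ be the truncation of $3-S_s/(cs)$ to $[0,1]$. This function is piecewise affine on a finite tree, and both norms are at most $C^s$. Thus
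\[\Pr\big(S_s(x_i)\leq2cs\big)\leq Ce^{-\lambda s}+C^si^{-1/5}.\]
Let $l$ be large and $s=\lfloor\sqrt l\rfloor$. Then this probability is $O(e^{-\lambda s})$ for $i\geq2^{l/2}$. If $n$ lies in a bad interval of length between $2^l$ and $2^{l+1}$, then $S_s(x_i)\leq2cs$ for $\gg2^l$ indices $i\geq2^{l/2}$ with $|i-n|\leq2^{l+1}$. By Markov's inequality this has probability $O(e^{-\lambda\sqrt l})$, which is summable over $l$.
\end{proof}

Let $E$ be the maximal unramified extension of $K_{\mathfrak p}$, and let $\Omega$ be the module of differentials of $\overline{\mathbb{Z}}_p$ over $\mathcal O_E$. For $\omega\in\Omega$, let $o(\omega)\geq0$ be the valuation of its annihilator. Put $\delta(x)=o(\dd x)$ if $|x|\leq1$, and $\delta(x)=o(\dd(1/x))$ otherwise. Let $F/E$ be finite with uniformizer $\pi$. Then $\Omega_{\mathcal O_F/\mathcal O_E}=\mathcal O_F\,\dd\pi$ embeds in $\Omega$, and $\delta(F):=o(\dd\pi)$ is the valuation of the different \cite{Fon}. Recall also that $\delta(F')-\delta(F)\leq1+\log[F':F]$.

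The quantity $\delta(F)-\delta(x)$ measures how far $\dd x$ is from generating the differentials of $F$. It tends to decrease along backward orbits:

\begin{lemma}\label{defect}
There are constants $c_0$ and $C_1$ such that the following hold whenever $x=\phi(y)$.
\begin{enumerate}
\item $\max\{\delta(x),c_0\}=\max\{\delta(y)-\beta_0(y),c_0\}$.
\item If $x\in\PP^1(F)$ and $\delta(x)>c_0$, then
\[\delta(F(y))-\delta(y)\leq\max\{C_1,\;\delta(F)-\delta(x)+c/2-\beta(y)\}.\]
\end{enumerate}
\end{lemma}
\begin{proof}
Work in charts in which $x$ and $y$ are integral, and write $\phi=A/B$ using $\Phi$. Then $B(y)$ divides the resultant $r$ of $\Phi$. Differentiating $B(y)x=A(y)$, we obtain
\begin{equation}\label{chain}
r\,\dd x=\big(r\phi'(y)\big)\,\dd y.
\end{equation}
This gives (1), with $c_0=\ord r$.

For (2), put $F'=F(y)$, $e=\delta(F')-\delta(y)$ and $a=\delta(F')-\delta(F)$. By (1), we have $e=\delta(F)-\delta(x)+a-\beta_0(y)$. As $a$ and $\beta$ are bounded, we may assume that $\beta_0(y)$ is bounded. Then the other preimages of $x$ are at distance $\gg1$ from $y$. It suffices to show that $a\leq c/2$ when $e$ is large.

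Let $\pi$ be a uniformizer of $F'$, and write $y=\sum_{i<[F':E]}h_i\pi^i$ with $h_i\in\mathcal O_E$. The non-zero terms of $\sum ih_i\pi^{i-1}$ have distinct valuations, so $\ord(ih_i)\geq e-1$ for all $i$. Let $\tau\neq1$ be an $F$-embedding of $F'$, and write $\tau\pi=(1+u)\pi$. If $\ord u\geq\epsilon>0$, then the identity $\binom il=\frac il\binom{i-1}{l-1}$ gives
\[\ord\big((1+u)^i-1\big)\geq\ord i-O_\epsilon(1),\qquad\text{so that}\qquad\ord(\tau y-y)\geq e-O_\epsilon(1).\]
This is impossible for large $e$, so $\ord u<\epsilon$. Also $\ord\pi<\epsilon$ for large $e$, since $\delta(F')\geq e$. Therefore $a=\sum_{\tau\neq1}\ord(\tau\pi-\pi)\leq2d\epsilon$.
\end{proof}

Lemma \ref{defect} is useless if the differentials $\dd x_n$ all vanish. To rule this out, we need two more lemmas.

\begin{lemma}\label{continuity}
Let $u_i,z_i$ be finitely many rational functions on a smooth projective curve $W/\Qb$ such that $\sum u_i\,\dd z_i=0$ as a form on $W$. Then the function $y\mapsto o\big(\sum u_i(y)\,\dd(z_i(y))\big)$ on $\Qb$-points extends continuously to the subset of $W^{\mathrm{an}}$ on which all $|u_i|,|z_i|\leq1$.
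\end{lemma}
\begin{proof}
Over a finite extension $F/E$ with uniformizer $\pi$, choose a semistable model on which the $u_i$ and $z_i$ extend to morphisms to $\PP^1$. Our subset consists of the points reducing into the open set $\mathcal U$ on which they are regular. Since $\Omega_{\mathcal U/\mathcal O_F}$ is flat over $\mathcal O_F$, the form $\sum u_i\,\dd z_i$ vanishes in it. Hence, on each affine open subset of $\mathcal U$, the form equals $\lambda\,\dd\pi$ in $\Omega_{\mathcal U/\mathcal O_E}$ for some regular function $\lambda$. There, our function is $\max\{0,\delta(F)-\ord\lambda(y)\}$.
\end{proof}

\begin{lemma}\label{tate}
Given $k$, there is an integer $m$ with the following property. Let $a\in\Qb$, let $l\geq k$, and let $F=E(a,\varepsilon)$, where $\varepsilon$ is a root of unity of order $p^n$ with $n\geq m+l$ and $n$ large in terms of $a$. If $u\in F$ has $|\ord u|\leq k$, and if $\omega\in\Omega$ satisfies $p^{m+l}\omega=p^lu\,\dd\varepsilon/\varepsilon$, then $o(\tau\omega-\omega)>1$ for some $\tau\in\Gal(\Qb/F)$.
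\end{lemma}
\begin{proof}
By Fontaine's theorem \cite{Fon}, $\Omega\cong(\Qb/\mathfrak a)(1)$ for a fixed fractional ideal $\mathfrak a$, with $\dd\varepsilon/\varepsilon$ corresponding to $p^{-n}$. So $\omega$ corresponds to $up^{-n-m}+w$ with $w\in p^{-m-l}\mathfrak a$. Let $\chi$ be the cyclotomic character. If the conclusion fails, then
\[\ord\Big(up^{-m}\,\frac{\chi(\tau)-1}{p^n}+\tau w-w\Big)\geq-O(1)\quad\text{for all }\tau,\]
where the constant depends only on $E$. Apply this to $\tau\in\ker\chi$. By Ax's lemma \cite{Ax}, we may then assume that $w\in F(\mu_{p^\infty})$, at the cost of increasing the constant.

For $n$ large in terms of $a$, the normalized trace $F(\mu_{p^\infty})\to F$ lowers valuations by at most one \cite[\S3.1]{Tate}, and some $\tau$ has $\ord(\chi(\tau)-1)=n$. The trace kills $\tau w-w$, so $m\leq k+O(1)$. Any larger $m$ has the required property.
\end{proof}

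The next result plays the role of the non-vanishing of the Kodaira--Spencer map. Its proof is a non-linear version of Fontaine's argument for the non-vanishing of Hodge--Tate periods.

\begin{theorem}\label{KS}
With positive probability, $\delta(x_n)\to\infty$.
\end{theorem}
\begin{proof}
Suppose not. If $\delta(x_n)$ is large in terms of $J$, and $n+1$ lies in no bad interval of length at least $J$, then $\delta(x_i)\to\infty$ by Lemma \ref{defect}(1). Hence Lemma \ref{bad} gives
\begin{equation}\label{tight}
\lim_{R\to\infty}\ \sup_n\ \Pr\big(\delta(x_n)>R\big)=0.
\end{equation}

By Northcott's theorem, $\xi_{n+1}\notin K(\xi_n)$ for infinitely many $n$. For each such $n$, choose $\tau_n\in\Gal(\Kb/K(\xi_n))$ moving $\xi_{n+1}$. Let $N$ be full at depth $s-1$. Along a subsequence, the points $(\xi_{n+s},\tau_n\xi_{n+s})$ lie on a single component $W$ of the curve $\phi^s(x)=\phi^s(x')$. This component corresponds to a pair of vertices of level $s$ with different first letters. Since $N^{(1)}\leq G$, the stabilizer of this pair induces $G\times G$ on the two subtrees. Consequently, all the curves $W_i=(\phi^i,\phi^i)^{-1}(W)$ are irreducible.

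The conjugates of $(\xi_{n+s+i},\tau_n\xi_{n+s+i})$ over a fixed field of definition of $W$ equidistribute on the normalization of $W_i$. The limit $\nu_i$ is the normalized pullback of $\mu$ by $x$. Thus $\nu_{i+l}$ arises from $\nu_i$ by choosing two independent random branches of length $l$.

Fix an integer $m$, and put $j=s+i$. At the classical points of $W_i$ near $\supp\nu_i$ at which the coefficients are integral, define elements of $\Omega$ by
\[\omega_i=p^{-m}(\phi^j)'(x)\,\dd x,\qquad\omega_i'=p^{-m}(\phi^j)'(x')\,\dd x'.\]
By Lemma \ref{continuity}, the function $o(\omega_i-\omega_i')$ extends continuously. \textbf{We claim that it vanishes} at each $\eta\in\supp\nu_i$ at which both $(\phi^j)'(x)$ and $(\phi^j)'(x')$ have valuation greater than $m+c_0+R_0$.

Let $V$ be a small neighborhood of $\eta$. The points of $W_{i+l}$ above $V$ for which both branches are regular for $l$ steps, and remain in the open unit disc, form an open set of measure at least $\nu_i(V)/4$. By (\ref{tight}) and equidistribution, this set contains a classical point with $\delta(x),\delta(x')\leq R$, where $R$ does not depend on $l$. At that point, the coefficients of $\omega_{i+l}$ and $\omega'_{i+l}$ have valuation at least $3cl$, so both forms vanish if $3cl\geq R$. By (\ref{chain}), they equal $\omega_i$ and $\omega_i'$ at the image point in $V$. Shrinking $V$ proves the claim.

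Now take $\zeta\in Z$, and choose $k_0\geq0$ such that $p^{-k_0}$ is less than the diameter of $\zeta$. Choose $a_n\in\Qb$ tending to $\zeta$, and put $t_n=a_n+p^{k_0}\varepsilon_n$. Here $\varepsilon_n$ is a root of unity whose order is a power of $p$, at least $p^n$ and large in terms of $a_n$. Then $t_n\to\zeta$. Moreover, $\dd t_n=u_n\,\dd\varepsilon_n/\varepsilon_n$ for some $u_n\in F_n=E(a_n,\varepsilon_n)$ of valuation $k_0$. As $\zeta$ is not classical, $|\ord(u_n(\phi^s)'(t_n))|$ is eventually at most some $k$. Let $m$ be given by Lemma \ref{tate}.

Choose points $(t_n,t_n')\in W$, and continue both coordinates along regular branches to $(y_n,y_n')\in W_i$. Here $i$ is fixed, and so large that both derivatives have valuation greater than $m+c_0+R_0+1$. For all $\tau\in\Gal(\Qb/F_n)$, the point $(\tau y_n,y_n')$ also lies on $W_i$, and the claim applies to every limit of such points as $n\to\infty$. By compactness, $\omega=p^{-m}(\phi^j)'(y_n)\,\dd y_n$ satisfies $o(\tau\omega-\omega)\leq1$ for all $\tau$ once $n$ is large. On the other hand, (\ref{chain}) gives $p^{m+l}\omega=p^l(\phi^s)'(t_n)\,\dd t_n$ for a fixed large $l$. This contradicts Lemma \ref{tate}.
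\end{proof}

\section{Dynamical Galois groups and bounded derivations}
We now turn the differentials of the last section into derivations of function fields. A derivation $\partial$ is \emph{bounded by $C$} on a valued field if $|\partial z|\leq C|z|$ for all $z$.

Let $r\in\{1,2\}$, and let $\FF$ be $\KK(x)$ or $\KK(x)\KK(x')$ accordingly, where $x$ and $x'$ are independent variables. Its Galois group over the function field of $(\PP^1)^r$ is $G^r$. Let $y_n\in(\PP^1\smallsetminus P)^r(K(\xi_n))$, for $n$ in an infinite set, be a generic sequence with first coordinate $\xi_n$ and canonical height tending to zero. The absolute Galois group of $K(\xi_n)$ acts on the $r$ preimage trees through a subgroup of $\GG^r$. After passing to a subsequence, these subgroups agree on each fixed level, for large $n$, with a limit group. Let $\Lambda$ be the intersection of this limit with $G^r$, and let $M\subseteq\FF$ be its fixed field.

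\begin{theorem}\label{derivation}
There is a constant $C_\phi$, independent of the sequence, and an absolute value on $\FF$ above $\mathfrak p$, with the following properties. The restriction to $\Kb(x)$ is a point of $\supp\mu$. Moreover, for each $g\in G^r$, the field $gM$ embeds isometrically in a complete field carrying a $\Kb$-derivation $\partial$ that is bounded by $C_\phi$ and has $\partial x=1$.
\end{theorem}
\begin{proof}
By Theorem \ref{KS} and martingale convergence, we may choose the embedding $\Kb\subset\Qb$ so that the probability that $\delta(x_n)\to\infty$, given $\sigma\in\Gal(\Kb/K')$, tends to one as $K'$ runs through an exhausting sequence of Galois extensions of $K$.

The field $M$ is the union of the function fields of finite covers $Y_i\to(\PP^1)^r$, one for each level. For large $n$ the point $y_n$ lifts to $Y_i$, and for each $z\in M$ the value $z(y_n)$ lies in $K'(\xi_n)$, where the number field $K'$ depends only on $z$. The measures $\nu_Y$ of the finite covers inside $\FF$ define a $G^r$-invariant probability measure on the absolute values of $\FF$. Choose an absolute value in the support of its restriction to $\{x\in Z\}$. By invariance, it suffices to treat $g=1$. As $M$ is countable, there are open sets $V_i\subseteq Y_i^{\mathrm{an}}$ with $\theta_i=\nu_{Y_i}(V_i\cap x^{-1}Z)>0$ such that $|z(q_i)|\to|z|$ for all $z\in M$ and all choices of $q_i\in V_i$.

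Fix $i$. Choose a large number field $K_i$, condition on $\sigma\in\Gal(\Kb/K_i)$, and then choose $m$ and $J$ large. By the first paragraph and Lemma \ref{bad}, each of the following holds with probability at least $1-\theta_i/3$:
\begin{itemize}
\item $\delta(x_l)>\max\{c_0,i\}$ for all $l\geq m$;
\item $n$ lies in no bad interval of length at least $J$.
\end{itemize}
By equidistribution, with probability at least $\theta_i-o(1)$ we also have $\sigma(y_n)\in V_i$ and $S_j(x_n)>cj-R_1-1$ for $j\leq J$. So for large $n$, some $\sigma$ satisfies all these conditions. Then $S_j(x_n)>cj-R_1-1$ for all $j\leq n$. Applying Lemma \ref{defect}(2) to the fields $K_iE(x_l)$ for $m\leq l<n$, we obtain for large $n$
\[\delta(K_iE(x_n))-\delta(x_n)\leq C_1+R_1+1\leq C_2,\]
where $C_2$ is a fixed integer. Put $q_i=\sigma(y_n)$ and $F_i=K_iE(x_n)$. We may assume that the $K_i$ increase to $\Kb$.

Let $\mathcal F$ be the metric ultraproduct of the $F_i$, that is, the ring of bounded sequences modulo those tending to zero along a non-principal ultrafilter. It is a complete field, and $z\mapsto(z(q_i))$ embeds $M$ isometrically in it. For $z_i\in\mathcal O_{F_i}$ we can write $p^{C_2}\,\dd z_i=\lambda_i\,\dd(x(q_i))$, where $\lambda_i\in\mathcal O_{F_i}$ is unique modulo $p^i$. The rule $\partial(z_i)=p^{-C_2}(\lambda_i)$ therefore extends to a derivation of $\mathcal F$, which is bounded by $p^{C_2+2}$ and has $\partial x=1$. It kills $\Kb$, since the differential of a fixed element is killed by a fixed power of $p$.
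\end{proof}

We compare the conjugates $gM$ using Dwork's generic disc.

\begin{lemma}\label{compositum}
Let $\partial$ be a derivation of a valued field extending $(\mathbb{Q},|\cdot|_p)$. Suppose that $\partial$ is bounded by $C$ on each of a family of $\partial$-stable subfields, and that the ring they generate is a field. Then $\partial$ is bounded by $pC$ on that field.
\end{lemma}
\begin{proof}
Fix $\rho<1/(pC)$. The homomorphism $z\mapsto\sum\partial^n(z)X^n/n!$ sends each subfield, and so the ring they generate, to series converging on $|X|\leq\rho$. Non-zero elements go to units, and the constant term of a unit is dominant. Thus $\rho\,|\partial z|\leq|z|$.
\end{proof}

On the other hand, for the absolute value of Theorem \ref{derivation},
\begin{equation}\label{unbounded}
\partial_x=\partial/\partial x\ \text{ is unbounded on }\KK(x_v)\text{ for every vertex }v.
\end{equation}
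Indeed, a regular branch above $x_v$ gives elements $x_w$, with $|w|=|v|+j$, for which $|x_w|\leq1$ and $|\partial_xx_w|\geq p^{3cj-R_0}|\partial_xx_v|$.

\begin{proof}[Proof of Theorem \ref{thm:full} when $\phi$ is not a generalized Latt\`es map]
Let $(\xi_n)$ be a branch of the backward orbit of $\alpha$, with its finitely many points in $P$ removed, and take $r=1$. By Theorem \ref{derivation} and Lemma \ref{compositum}, $\partial_x$ is bounded by $pC_\phi$ on the Galois closure of $M$. So the normal core of any limit group $\Lambda$ acts non-trivially on level $j$, provided that $p^{3cj-R_0}>pC_\phi$. By Theorem \ref{structure}(2), every such $\Lambda$ is full at one fixed depth $s$.

Fix $k\geq1$. It follows that $\Gamma_{\xi_n}[k]\supseteq G[k]$ for all large $n$: if this failed for infinitely many $n$, then a limit group for the corresponding points $\xi_{n-s}$ would not be full at depth $s$. In particular, for large $m$, every iterated preimage of $\xi_m$ is conjugate over $K$ to some $\xi_n$ with $n\geq m$. Since the branch was arbitrary, K\"onig's lemma shows that
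\begin{equation}\label{HIT}
\Gamma_\xi[k]\supseteq G[k]\ \text{ for almost all $\xi$,}
\end{equation}
that is, for all but finitely many points $\xi$ of the backward orbit.

Put $H_\xi=\Gamma_\xi\cap G$. The sections of $H_\xi$ are the groups $H_{\xi'}$ of the iterated preimages $\xi'$ of $\xi$. By Theorem \ref{structure}(1) and (4), we may choose $k_1$ such that the rank of $G[k_1]$ exceeds that of $\GG/G$. As $\Gamma_\xi/H_\xi$ embeds in $\GG/G$, we deduce from (\ref{HIT}) that $H_\xi[k_1]\neq1$ for almost all $\xi$.

Let $(N')^{(k_1)}$ be full at depth $s_1\geq k_1$, and let $k$ be as in Theorem \ref{frattini}. By (\ref{HIT}), for almost all $\xi$ the group $H_\xi\St(s_1+k)$ is normal in $G$, and so contains $(N')^{(k_1)}$. Taking sections at depth $s_1$, we see that $H_\xi[k]=G[k]$ for almost all $\xi$. Theorem \ref{frattini} now gives $H_\xi=G$ for almost all $\xi$. Finally, $\Gamma_\xi G$ always has index at most $[K(\xi):K]$ in $\GG$.
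\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:open} when $\phi$ is not a generalized Latt\`es map]
The group $G$ has infinite rank, so it is not virtually nilpotent. By Theorem \ref{structure}, condition (2) therefore says that $\Gamma_\alpha$ contains a non-trivial normal subgroup $R$ of $G$. As $\Gamma_\alpha G=\GG$, the last assertion of the theorem follows from Theorem \ref{structure}(3).

Assume (2). Then $\Gamma_\alpha$ fixes no end, so $\alpha$ is not periodic. Suppose that $(\alpha,\alpha)$ lies on a non-diagonal curve of period $l$, and take a backward orbit of $(\alpha,\alpha)$ under $(\phi^l,\phi^l)$ on that curve. Its points are distinct, so they eventually leave the diagonal. The $n$-th point has $O(d^{ln})$ Galois conjugates. But its $R$-orbit has $\gg d^{2ln}$ elements, since $R$ contains $(N')^{(m)}$ for all large $m$. This proves (1).

Now assume (1), and put $H=\Gamma_\alpha\cap G$. By Theorem \ref{thm:full}, $H$ is full at some depth $m$. Suppose first that $\supp(H\cap F(w))=\partial T\smallsetminus[w]$ for all $w$ of level $m$. By (\ref{meet}), each $(H\cap\rist(w))|_w$ is then a non-trivial normal subgroup of $G$. Their intersection $R$ is non-trivial, and $R^{(m)}\leq H$, which gives (2).

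Otherwise, there are vertices $w$ and $v$, with $|w|=m$ and $[v]\cap[w]=\varnothing$, such that $(H\cap F(w))|_v=1$ and $H_w|_v=G$. \textbf{It is our goal to show that this is impossible.} Put $\Delta=(H_v\cap H_w)|_w$, an open subgroup of $G$. Then $h|_w\mapsto h|_v$ defines a surjection $\theta:\Delta\to G$.

\textbf{Step 1: a map between the two subtrees.} This step follows the rigidity arguments of \cite{LN}. Put $B_u=\supp\theta(\Delta\cap\rist(u))$. As $u$ runs over a fixed level, these sets are disjoint, since the groups commute. They also cover $\partial T$, since the product of the groups is normal in $G$ with virtually nilpotent quotient. Hence there is a continuous map $f:\partial T\to\partial T$ with $f^{-1}[u]=B_u$. Viewed as a map $[v]\to[w]$, it is equivariant for the stabilizer of $v$ and $w$ in $\Gamma_\alpha$, as this group normalizes $H_v\cap H_w$.

The non-empty $B_u$ of a given level form a system of blocks for $G$, each of measure $\asymp d^{-|u|}$. Let $[u']$ be the smallest cylinder containing $B_u$. For each child $u''$ of $u'$, the group $u''*N$ fixes a point of $B_u$, and so preserves $B_u$. Thus $B_u$ is a union of cylinders of level $|u'|+O(1)$. Consequently $|u'|=|u|+O(1)$, and $f$ is bi-Lipschitz.

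\textbf{Step 2: a generic sequence.} Fix an end $a$, put $b=f(a)$, and choose $e$ such that $f[a_n]\subseteq[b_{n-e}]$ for all $n\geq e$. Let $\xi_n$ and $\xi_n'$ be the preimages of $\alpha$ at the vertices $va_n$ and $wb_{n-e}$. After enlarging $K$, equivariance gives $\xi_n'\in K(\xi_n)$.

We claim that $y_n=(\xi_n,\xi_n')$ is generic. If not, then infinitely many $y_n$ lie on an irreducible curve. Apply a fixed iterate of $\phi$ to one coordinate, so that the two levels become equal. The resulting curve contains infinitely many points of height tending to zero, so it is preperiodic by the dynamical Bogomolov theorem of Ghioca, Nguyen and Ye \cite{GNY}. The cycle of curves into which it falls contains $(\alpha,\alpha)$, and also a pair of distinct points of level $m$. This contradicts (1).

Thus Theorem \ref{derivation} applies with $r=2$. The rescaled maps $[a_n]\to[b_{n-e}]$ are uniformly bi-Lipschitz. Along a subsequence they converge to a continuous injection, again denoted $f$, and
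\begin{equation}\label{graph}
f\circ\gamma=h\circ f\quad\text{for all }(\gamma,h)\in\Lambda.
\end{equation}

\textbf{Step 3: uniqueness of the derivation.} Let $M_0\subseteq\FF$ be a field containing $\Kb(x,x')$ such that $M_0\KK(x')$ contains some $\KK(x_v)$. Suppose that $\partial_x+\lambda\partial_{x'}$ is bounded on $M_0$, where $\lambda$ lies in a valued extension of $M_0$. Then $\partial_{x'}$ is unbounded on $M_0$. Otherwise, $\partial_x$ would be bounded on both $M_0$ and $\KK(x')$, contrary to Lemma \ref{compositum} and (\ref{unbounded}). Choosing $z_i\in M_0$ with $|\partial_{x'}z_i|/|z_i|\to\infty$, we obtain
\[\lambda=-\lim\,\partial_xz_i/\partial_{x'}z_i.\]
So $\lambda$ lies in the completion $\widehat{M_0}$, and is determined by $M_0$.

By (\ref{graph}), we have $gM\cdot\KK(x')=\FF$ for all $g\in G^2$. Hence the derivation of Theorem \ref{derivation} has the form $\partial_g=\partial_x+\lambda_g\partial_{x'}$ with $\lambda_g\in\widehat{gM}$, and it preserves $\widehat{gM}$. By equivalence of norms, it remains bounded on each finite extension of this field.

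Choose new vertices $u,v,v'$ with $f[v]\subseteq[u]$ and $f[v']\cap[u]=\varnothing$. Let $M_0$ be the subfield of $\KK(x_v)\KK(x_u')$ fixed by the stabilizer of $(v,u)$ in $\Lambda$. By (\ref{graph}), $M_0\KK(x')\supseteq\KK(x_v)$. If $g\in1\times F(u)$, then $g$ fixes $M_0$ pointwise, so $M_0\subseteq(gM)(x_v,x_u')$ and $\partial_g$ is bounded on $M_0$. Therefore all these $\lambda_g$ are equal to a single $\lambda\in\widehat{M_0}$, and the $\partial_g$ restrict to a single derivation $\partial$ of $\widehat{M_0}$.

The field $\FF_0=\Kb(x,x',\lambda,\partial\lambda,\partial^2\lambda,\dots)$ lies in each of these fields $\widehat{gM}$, and $\partial$ extends uniquely from $\FF_0$ to its algebraic extension $\FF\FF_0$. By Lemma \ref{compositum}, $\partial$ is bounded on the compositum of the fields $gM\cdot\FF_0$ with $g\in1\times F(u)$.

\textbf{Step 4: the contradiction.} By (\ref{unbounded}), it remains to show that this compositum contains $\KK(x_{v'})$. Suppose that $(\gamma,\kappa^{-1}h\kappa)\in\Lambda$ for all $\kappa\in F(u)$. Let $a\in[v']$ and $b=f(a)$. Then (\ref{graph}) gives $h\kappa b=\kappa hb$ for all such $\kappa$. If $hb\neq b$, we can choose $\kappa\in\rist(b_n)\leq F(u)$, with $n$ large, moving $b$ and fixing $hb$; this is impossible. Hence $hb=b$, and so $\gamma a=a$. Thus $\bigcap_gg\Lambda g^{-1}$ fixes $\KK(x_{v'})$, as required.
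\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:open} and \ref{thm:full} in general]
Let $\phi$ be a non-special generalized Latt\`es map. By \cite[\S2.3 and \S4]{Pak}, the universal cover $\pi:\PP^1\to\PP^1$ of its maximal orbifold satisfies $\pi\circ\psi=\phi\circ\pi$, where $\psi$ is not a generalized Latt\`es map and this square is birationally a fiber product. Then $\psi$ is PCF, and it has a periodic critical point only if $\phi$ does. After enlarging $K$, its iterated monodromy groups are open subgroups of those of $\phi$.

Let $\xi\notin P$. Then $\nu(\xi)=1$, since otherwise $\nu>1$ on the whole backward orbit of $\xi$. So if $\pi(\tilde\xi)=\xi$, then $\tilde\xi$ is not postcritical for $\psi$, and $\pi$ identifies the two preimage trees. This gives Theorem \ref{thm:full} for $\phi$. Likewise, no non-trivial deck transformation of $\pi$ fixes $\tilde\alpha$, so condition (1) for $(\phi,\alpha)$ implies condition (1) for $(\psi,\tilde\alpha)$. Taking a normal core, we obtain (2) for $\phi$, and finite index when there is no periodic critical point. Conversely, a subgroup $R$ as in (2) contains a non-trivial normal subgroup of the geometric group of $\psi$, so the orbit count above gives (1).
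\end{proof}

\begin{remark}\label{rem:Kummer}
The nilpotent quotient in Theorem \ref{thm:open} is necessary. For $\phi(x)=x^2-1$, the generic preimage tower contains all $2$-power roots of $t$ and of unity \cite{Basilica}. If $\alpha=\sqrt{-1}$, then the roots of $t$ specialize to constants, so $\Gamma_\alpha$ has infinite index. Yet $\alpha$ is wandering, and condition (1) holds by the classification in \cite{MS}.

In general, $G/R\St(n)$ is a quotient of a fixed finitely generated virtually nilpotent group, and its exponent divides $(d!)^n$. So (2) implies that $\Gamma_\alpha[n]$ has index at most $C^n$ in $\GG[n]$, while $\log\#\GG[n]\gg d^n$ by Theorem \ref{structure}(1).
\end{remark}

\begin{remark}
Our proofs are not effective: they bound neither the index in Theorem \ref{thm:open} nor the number of exceptions in Theorem \ref{thm:full}. They also do not apply to postcritically infinite maps, for which $G$ need not be finitely generated and no Lyapunov exponent need be negative.
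\end{remark}

\end{document}
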